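\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\EXP}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bN}{\mathbf N}
\newcommand{\bD}{\mathbf D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Exponential boundary layers in Lorentz tubes]
{Exponential boundary layers and exact density profiles
in periodic and non-periodic Lorentz tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

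\begin{abstract}
We study the steady state of a finite horizon Lorentz tube of length $L$ which is fed at one
end and absorbs at both ends. For periodic tubes, Dolgopyat and N\'andori showed that the
density profile tends to a linear function. We determine the steady state, in every cell, up
to an error $O(e^{-\gamma L})$. The profile is exactly linear apart from exponentially decaying
boundary layers, and the current is $\mathrm{const}/(L+\lambda)+O(e^{-\gamma L})$. Moreover,
periodicity is not needed. In every tube with uniformly bounded geometry the profile is linear
in a harmonic coordinate, and the total resistance is a sum of local terms, with the same
accuracy. The main tool is a Poincar\'e inequality for functions which are constant on stable
manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Fick's law predicts that a long conductor joining two reservoirs has a linear density profile
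and carries a current inversely proportional to its length. Transport theory predicts much
more. The details of the boundaries should be felt only within a few free paths. Further
inside, the profile should be exactly linear, each boundary being summarized by an effective
density and an extrapolation length. The purpose of this paper is to prove this finer picture
for a deterministic system.

The leading order is due to Dolgopyat and N\'andori \cite{DN}. They inject particles into a
periodic finite horizon Lorentz tube with absorbing ends, the initial distribution being a
standard family $\cG$. They prove that the mean number of particles in the $k$th cell of a
semi-infinite tube tends to a constant $c(\cG)$, and that in cell $\lfloor xL\rfloor$ of a tube
of length $L$ it tends to $c(\cG)(1-x)$, for fixed $0<x<1$. Their argument rests on local limit
theorems. It uses periodicity and gives no rate. It was extended to planar rectangles in
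\cite{NT}. Linear profiles are also known in a low density limit \cite{BNPP} and for random
reflections \cite{CPSV}. In the physics literature, the bulk of the periodic tube is described
by a formal series, the Lebowitz--McLennan state \cite{Ga,BGG}, and exponential decay of
boundary effects was observed numerically in \cite{BGG}. For non-periodic scatterers we mention
the results on recurrence, ergodicity and mixing in \cite{Le,CLS,CL}, the limit theorems for
local perturbations in \cite{DSV}, and the survey \cite{DL}.

In the setting of \cite{DN} we show (Corollary \ref{cor:per}) that, for all $0\le k<L$, the
mean number of particles in cell $k$ is
\[
c(\cG)\,\frac{L+\lambda'-k}{L+\lambda}+O\Big(e^{-\gamma k}+\frac{e^{-\gamma(L-k)}}{L}\Big),
\]
where $\lambda,\lambda'$ depend only on the scatterers. We also prove convergence of the
Lebowitz--McLennan series and identify it with the bulk state. This is a special case of
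Theorem \ref{thm:main}, which holds for \emph{every} tube with uniformly bounded geometry and
gives the whole dependence of the steady state on $L$ up to $O(e^{-\gamma L})$. By Theorem
\ref{thm:local}, each cell and each end contributes a resistance which depends exponentially
weakly on distant scatterers. For random tubes this yields the fluctuations of the current and
of the profile (Corollary \ref{cor:rand}). The exponential decay of the boundary layers cannot
be improved (Remark \ref{rem:opt}). We do not know of an earlier proof of exponential accuracy,
even for periodic tubes. The time dependent problem, also studied in \cite{DN}, is not treated
here.

Theorems \ref{thm:main} and \ref{thm:local} use neither limit theorems nor decay of
correlations. The end through which a particle leaves is a function constant on stable
manifolds. Its averages over unstable manifolds form a martingale, and the variance of the
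increments plays the role of a Dirichlet energy. We prove a Poincar\'e inequality for this
energy (Proposition \ref{prop:P}). An energy estimate, modelled on Saint-Venant's principle in
elasticity \cite{To}, then shows that an invariant function with zero flux is constant up to an
exponentially small error (Proposition \ref{prop:grad}).

Several other ideas are borrowed. Standard pairs, and their comparison along a Cantor set of
stable manifolds, come from the coupling method of Young, Chernov and Dolgopyat (see
\cite[Chapter 7]{CM}). Harmonic coordinates are used for random walks on a strip in \cite{DG}.
The observation that an invariant hypersurface must grow either in the past or in the future,
which we apply to sets of finite perimeter, appears in \cite{CS}.

The paper is organized as follows. Section \ref{ScPrel} collects the facts about billiards
that we use, and Section \ref{ScRes} states the results. Sections \ref{ScP} and \ref{ScGrad}
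prove the Poincar\'e inequality and the gradient estimate. The theorems are proved in Section
\ref{ScMain} and the corollaries in Section \ref{ScCor}. Two geometric lemmas are proved in the
appendices.

\section{Preliminaries}\label{ScPrel}

\subsection{Notation}
The letters $C$ and $\gamma$ denote large and small positive constants, which may change from
line to line. They, and the constants in $O(\cdot)$, depend only on the numbers $K$ and $C_0$
fixed below. Further dependence is shown by a subscript. We write $\nu(g)=\int g\,d\nu$.

\subsection{Lorentz tubes}
Fix $K\ge2$. A \emph{tube} $Q$ is the cylinder $\mathbb R\times(\mathbb R/\Z)$ with a family of
convex scatterers removed, such that, after lifting to the plane,
\begin{itemize}
\item the boundaries are $C^3$, their curvature lies in $[1/K,K]$, and its derivative is
bounded by $K$;
\item distinct scatterers are at distance at least $1/K$;
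\item every segment of length $K$ meets a closed scatterer.
\end{itemize}
No periodicity is assumed. Every tube of \cite{DN} is of this kind for some $K$.

Let $\Phi^t$ be the billiard flow on $Q\times S^1$, let $dm=dq\,dv$ be the Liouville measure,
and let $X$ be the horizontal coordinate. The collision space $M$ has the usual coordinates
$(r,\varphi)$. The collision map $F$ preserves $d\mu=\cos\varphi\,dr\,d\varphi$, and
$dm=d\mu\,dt$. Tangential collisions are counted. The time reversal
$\iota(r,\varphi)=(r,-\varphi)$ conjugates $F$ to $F^{-1}$. The $k$th \emph{cell} is
$\{k\le X<k+1\}$. We write $\one_k$ for its indicator on $Q\times S^1$, $M_k$ for the
corresponding part of $M$, and $\mu_k$ for the normalized restriction of $\mu$ to $M_k$. Both
$m(\one_k)$ and $\mu(M_k)$ lie in $[1/C,C]$.

\subsection{Standard pairs}
Let $\cS\subset M$ consist of $\partial M$, the homogeneity lines
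$\varphi=\pm(\pi/2-i^{-2})$, $i\ge i_0$, the vertical lines $\{X\in\Z\}$, and the vertical line
over the leftmost point of each scatterer. The components of $M\setminus\cS$ are rectangles,
each inside one $M_k$. An \emph{unstable curve} is an open graph $W=\{\varphi=\varphi(r)\}$
in a rectangle, with slope in $[1/K,2K]$. Its length is $|W|$. Stable curves are the images of
unstable curves under $\iota$. A probability measure $\ell=(W,\rho)$ with density $\rho$ on $W$
is a \emph{regular pair} if
\begin{equation}\label{eq:reg}
\operatorname{Lip}(\varphi')\le C_0,\qquad |\log\rho(x)-\log\rho(y)|\le C_0|x-y|^{1/3}.
\end{equation}
Here $i_0=i_0(K)$ is large, and $C_0$ is any sufficiently large constant.

Cut $W$ at the points $x$ with $F^jx\in\cS$ for some $0\le j\le n$. This gives a partition
$\cP_n$. Let $W_n(x)$ be the $F^n$-image of the element containing $x$, let $\ell_n(x)$ be the
normalized image of $\ell$ on it, and let $r_n(x)$ be the distance from $F^nx$ to the ends of
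$W_n(x)$. \emph{Standard pairs} are the pairs $\ell_n(x)$, $n\ge0$, arising from regular pairs.
We use the same notation for them. A \emph{standard family} $\cG$ is a probability mixture of
standard pairs, and $Z(\cG)$ is the mean of $1/|W|$. We always assume $Z(\cG)<\infty$. The
proper families of \cite{DN}, cut along the vertical lines, are of this form.

The stable manifold $W^s(x)$ is the maximal stable curve through $x$ whose images under all
$F^n$, $n\ge0$, are stable curves. If there is none, put $W^s(x)=\{x\}$. Thus points of one
stable manifold visit the same cells. Put $W^u(x)=\iota W^s(\iota x)$, and let $r^s(x)$,
$r^u(x)$ be the distances from $x$ to the ends of these curves. Let $\ell_x$ be the conditional
measure of $\mu$ on $W^u(x)$. When we work with $\mu$, $\cP_0$ is the partition into unstable
manifolds and $\cP_n=F^{-n}\cP_0$. This agrees with the previous definition for each $\ell_x$.
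In both cases $E_n$ denotes conditional expectation given $\cP_n$.

\begin{lemma}\label{lem:std}
There are $\Lambda>1$, $\vartheta<1$ and $n_0$ such that the following holds for every standard
pair $\ell=(W,\rho)$.
\begin{itemize}
\item[(a)] $F^n$ expands unstable curves, and contracts stable manifolds, by a factor at least
$\Lambda^n/C$. The pair $\ell$ satisfies \eqref{eq:reg} with $C$ in place of $C_0$, and
$\ell_n(x)$ is regular for $n\ge n_0$. Almost every $\ell_x$ is regular.
\item[(b)] (Growth lemma.) $\EXP_\ell|W_n|^{-1}\le C(1+\vartheta^n/|W|)$. Equivalently,
$\Prob_\ell(r_n<\eps)\le C\eps(1+\vartheta^n/|W|)$ for all $\eps>0$.
\item[(c)] $r^s(x)\ge C^{-1}\inf_{n\ge0}\Lambda^nr_n(x)$, and hence
$\Prob_\ell(r^s<\eps)\le C\eps/|W|$. Moreover,
\[
\mu\{x\in M_k:\min(r^s,r^u)<\eps\}\le C\eps,\qquad \int_{M_k}|W^u|^{-1}d\mu\le C.
\]
\item[(d)] The holonomy $\mathfrak h$ along stable manifolds, from $W$ to another standard
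curve $W'$, is absolutely continuous. Its Jacobian satisfies
$|\log J\mathfrak h(x)|\le C(|x-\mathfrak hx|^{1/3}+\angle(T_xW,T_{\mathfrak hx}W'))$.
If $x,y$ lie in its domain and in one element of $\cP_n$, then
$|\mathfrak hx-\mathfrak hy|+|\log J\mathfrak h(x)-\log J\mathfrak h(y)|\le C\vartheta^n$.
\end{itemize}
\end{lemma}

These are the classical local estimates of \cite[Chapters 4, 5 and \S7.4]{CM}. Their proofs use
only the bounds in the definition of a tube, and neither compactness of the table nor mixing.
See \cite{SYZ} for uniformity when the table changes from step to step, and \cite{Le,DSV} for
infinite tables.

Our vertical lines, boundedly many on each scatterer, are harmless. Suppose that $r_n(x)<\eps$
because of one of them. Then some $F^jx$, $j\le n$, is within $C\Lambda^{j-n}\eps$ of a vertical
line. By the usual growth lemma this has probability at most
$C\Lambda^{j-n}\eps(1+\vartheta^j/|W|)$, and summing over $j$ gives (b) with a larger
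$\vartheta$. Part (c) persists because $F^nx$ is at distance at least $r_n(x)/C$ from the
vertical lines.

Given a compact $r$-interval $I$ on a scatterer, call a stable manifold an \emph{$I$-leaf} if
its projection to the $r$-axis contains $I$. The next lemma is proved in Appendix \ref{AppA}.

\begin{lemma}\label{lem:leaf}
There is $\theta_0<1$ with the following property. Let $\ell=(W,\rho)$ be a standard pair, let
$V\subset W$ be an interval lying over $I$, and let $E$ be the set of points of $V$ which lie
on $I$-leaves. Then $\|\one_E-E_n\one_E\|_{L^2(\ell)}\le C|W|^{-1/2}\theta_0^n$ for all $n\ge0$.
\end{lemma}

We increase $\theta_0$ so that $\theta_0\ge\max(\Lambda^{-1/4},\vartheta^{1/3})$, and we put
$\theta=\theta_0^{1/6}$.

\subsection{Observables and test measures}
A \emph{test measure at $k$} is a signed measure $\nu$ on $M\cap\{|X-k|\le K+1\}$ of one of two
types. Either $\nu$ is a standard family, and then $\|\nu\|=Z(\nu)$, or $d\nu=g\,d\mu$ with
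\[
\|\nu\|:=\|g\|_\infty+\sup_n\theta^{-n}\|g-E_ng\|_{L^2(\mu)}<\infty .
\]
For example, $\|\mu_k\|\le C$.

Let $\cA_k$ be the space of functions on $Q\times S^1$ which are Lipschitz on the $k$th cell
and vanish outside it, with the Lipschitz norm $\|A\|$. Thus $\one_k\in\cA_k$. For $x\in M$ let
$\bar A(x)$ be the integral of $A$ over the free flight starting at $x$. If the corresponding
endpoints of the (lifted) flights of $x$ and $x'$ are $\delta$-close, then
\begin{equation}\label{eq:flight}
|\bar A(x)-\bar A(x')|\le C\|A\|\,\chi_\delta(x),\qquad
\chi_\delta:=\min\big(1,\delta/\dist(X,\Z)\big).
\end{equation}
Indeed, let $\dist(X(x),\Z)\ge2\delta$. If the flight of $x$ comes $\delta$-close to a side of
the cell, its horizontal speed is at least $\dist(X(x),\Z)/C$, so it stays that close for time
$O(\chi_\delta(x))$. During the rest of the flight we use the Lipschitz bound.

On each scatterer, $\{\dist(X,\Z)<\eps\}$ consists of boundedly many arcs of length
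$O(\sqrt\eps)$. So the growth lemma gives, for every standard family and every $n\ge0$,
\begin{equation}\label{eq:chi}
\EXP_\cG(\chi_\delta^2\circ F^n)\le CZ(\cG)\sqrt\delta .
\end{equation}
Elements of $\cP_n$ have length $O(\Lambda^{-n})$. Hence \eqref{eq:flight} and \eqref{eq:chi}
show that, for $A\in\cA_k$,
\[
d\nu_A:=\bar A\circ\iota\;d\mu
\]
is a test measure at $k$, with $\|\nu_A\|\le C\|A\|$ and $\nu_A(1)=m(A)$.

\section{Results}\label{ScRes}

\subsection{Density profile}
Let $a<b$ be integers and $L=b-a$. Particles move independently in $Q\cap\{a\le X<b\}$ and are
removed when they leave this set. They have been supplied since time $-\infty$ by one of the
following \emph{sources at $a$}.
\begin{itemize}
\item A standard family $\cG$ on $M\cap\{a\le X<a+K\}$. Particles with this distribution are
created at the times of a Poisson process of rate one, as in \cite{DN}.
\item The reservoir $\cR$ of unit density. Particles enter through $\{X=a\}$ as a Poisson
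process whose intensity is the inward flux of $m$. We put $Z(\cR)=1$.
\end{itemize}
Sources at both ends are handled by superposition. The steady state is a Poisson process, so it
is determined by its intensity $n^\cG_{a,b}$. For a standard family,
\[
n^\cG_{a,b}(A)=\EXP_\cG\int_0^{t_{a,b}}A(\Phi^tx)\,dt,
\]
where $t_{a,b}$ is the time of removal. The quantity studied in Theorem 2 of \cite{DN} is
$n^\cG_{0,L}(\one_{\lfloor xL\rfloor})$. The \emph{current} $J^\cG_{a,b}$ is the rate at which
particles leave through $\{X=b\}$.

\begin{theorem}\label{thm:main}
Every tube has real sequences $(\beta_j^-)$, $(\beta_j^+)$ and linear functionals $\xi$,
$B_j^-$, $B_j^+$, and every source $\cG$ at $a$ has an effective density
$\alpha(\cG)\in[0,CZ]$ and a linear functional $B_\cG$, where $Z=Z(\cG)$, such that the
following holds. For all $L=b-a\ge C$, $a\le k<b$, and $A\in\cA_k$ with $\|A\|\le1$,
\begin{align}
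J^\cG_{a,b}&=\frac{\alpha(\cG)}{\beta_b^+-\beta_a^-}+O(Ze^{-\gamma L}),\label{eq:J}\\
n^\cG_{a,b}(A)&=J^\cG_{a,b}\big[\beta_b^+m(A)-\xi(A)+B_a^-(A)+B_b^+(A)\big]
+B_\cG(A)+O(Ze^{-\gamma L}).\label{eq:n}
\end{align}
The boundary layers satisfy
\begin{equation}\label{eq:B}
|B_a^-(A)|\le Ce^{-\gamma(k-a)},\quad |B_b^+(A)|\le Ce^{-\gamma(b-k)},\quad
|B_\cG(A)|\le CZe^{-\gamma(k-a)}.
\end{equation}
In the semi-infinite tube, $n^\cG_{a,\infty}=\alpha(\cG)m+B_\cG$. For the reservoir,
$\alpha(\cR)=1$ and $B_\cR=0$.
\end{theorem}

Thus, away from the ends, all steady states lie exponentially close to the plane spanned by $m$
and $\xi$. The density in cell $k$ is an affine function of the \emph{harmonic coordinate}
$\xi_k=\xi(\one_k)/m(\one_k)$, and $\beta_a^-,\beta_b^+$ are the extrapolated ends in this
coordinate. The total resistance is
\[
\beta_b^+-\beta_a^-=(\xi_a-\beta_a^-)+\sum_{k=a}^{b-1}(\xi_{k+1}-\xi_k)+(\beta_b^+-\xi_b).
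\]
The next result says that all the terms here are bounded and local.

\begin{theorem}\label{thm:local}
For $k<l$ we have $|\beta_k^\pm-\xi_k|\le C$ and $(l-k)/C-C\le\xi_l-\xi_k\le C(l-k)$. If two
tubes coincide over $[k-n,k+n]$, then their values of $\xi_{k+1}-\xi_k$, and their values of
$\beta_k^\pm-\xi_k$, differ by at most $Ce^{-\gamma n}$.
\end{theorem}

\subsection{Periodic and random tubes}
For a tube of period one, let $\sigma^2=\lim n^{-1}\mu_0((X\circ F^n-X)^2)$, let
$\bar\kappa=m(\one_0)/\mu(M_0)$ be the mean free path, and let $D=\sigma^2/(2\bar\kappa)$ be the
diffusion coefficient.

\begin{corollary}\label{cor:per}
For a tube of period one there are numbers $\lambda,\lambda'$ such that, for every source $\cG$
at $0$, with $c(\cG)=\alpha(\cG)m(\one_0)$, and for all $L\ge C$ and $0\le k<L$,
\begin{align*}
n^\cG_{0,L}(\one_k)&=c(\cG)\frac{L+\lambda'-k}{L+\lambda}
+O\big(Ze^{-\gamma k}+ZL^{-1}e^{-\gamma(L-k)}\big),\\
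n^\cG_{0,\infty}(\one_k)&=c(\cG)+O(Ze^{-\gamma k}),\qquad
J^\cG_{0,L}=\frac{D\,c(\cG)}{L+\lambda}+O(Ze^{-\gamma L}).
\end{align*}
Up to adding a multiple of $m$, the functional $\xi$ is the Lebowitz--McLennan state
\begin{equation}\label{eq:LM}
\xi(A)=\frac1{D\,m(\one_0)}\lim_{n\to\infty}\int\bar A\cdot X\circ F^{-n}\,d\mu .
\end{equation}
\end{corollary}

Next, let $\omega=(\omega_j)_{j\in\Z}$ be i.i.d.\ letters from a finite alphabet, each of
positive probability. Let $Q(\omega)$ be tubes with a common $K$. Assume that shifting $\omega$
shifts the tube by one cell, and that the scatterers meeting cell $0$ depend on a fixed finite
set of letters.

\begin{corollary}\label{cor:rand}
There are $\bar R>0$ and $v\ge0$ such that, jointly in distribution as $L\to\infty$,
\[
L^{3/2}\Big(J^\cR_{0,L}-\frac1{\bar RL}\Big)\Rightarrow\frac{v}{\bar R^2}\,w(1),\qquad
\sqrt L\Big(\frac{n^\cR_{0,L}(\one_{\lfloor xL\rfloor})}{m(\one_{\lfloor xL\rfloor})}-1+x\Big)
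\Rightarrow\frac v{\bar R}\big(w(x)-xw(1)\big),
\]
as processes in $x\in[0,1)$, where $w$ is a standard Brownian motion. We have $v>0$ unless all
periodic sequences $\omega$ give the same resistance per unit length.
\end{corollary}

\begin{remark}\label{rem:opt}
The decay in \eqref{eq:B} cannot be superexponential. Take a periodic tube with a non-grazing
orbit which moves to the right and is periodic up to a translation. Let $\cG$ be supported away
from this orbit, with $\alpha(\cG)>0$. For a suitable constant $C'$, the points of cell $k$
within $e^{-C'(k-a+1)}$ of a mid-flight point of the orbit follow it backwards past $X=a-1$
without meeting the support of $\cG$. If $A\ge0$ is a bump function of norm one on this set,
then $n^\cG_{a,\infty}(A)=0$. Hence $|B_\cG(A)|=\alpha(\cG)m(A)$, which is only exponentially
small. Similarly $n^\cR_{a,b}(A)=n^\cR_{a-1,b}(A)=m(A)$ for large $b$, so that
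$B^-_{a-1}(A)-B^-_a(A)=(\beta_a^--\beta_{a-1}^-)m(A)$. The case of $B^+$ is symmetric.
\end{remark}

\subsection{Poincar\'e inequality and gradient estimate}
A \emph{forward function} is a bounded measurable $H:M\to\mathbb R$ which is constant on each
stable manifold. We associate with it
\[
h(x)=E_0H(x)=\ell_x(H),\qquad c_j=\mu_j(H),\qquad e_j=\int_{M_j}(h\circ F-h)^2d\mu .
\]
We also put $s_j=0$ if $H$ is constant on $M_j$, and $s_j=\sup_{M_j}|H\circ F-H|$ otherwise.

\begin{proposition}\label{prop:P}
There is $\eta>0$ such that, for every forward function, with
\[
P_k^2=\sum_{j\in\Z}e^{-\eta|j-k|}(e_j+s_j^2),
\]
we have $|c_{k+1}-c_k|+\|h-c_k\|_{L^2(M_k)}\le CP_k$. Moreover,
\[
|\ell(H)-c_k|\le C|W|^{-1/4}P_k,\qquad |\nu(H)-c_k\nu(1)|\le C\|\nu\|P_k
\]
for all standard pairs $\ell=(W,\rho)$ in $M_k$ and all test measures $\nu$ at $k$.
\end{proposition}

It is essential that $\|H\|_\infty$ does not appear here. Define the \emph{flux} of a function
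$g$ through $\{X=j\}$ by
\[
\Gamma_j(g)=\int g\,\big(\one_{\{X\ge j\}}-\one_{\{X\ge j\}}\circ F^{-1}\big)\,d\mu .
\]
The bracket is constant on unstable manifolds and vanishes for $|X-j|>K$. Together with time
reversal and the invariance of $\mu$, this gives
\begin{equation}\label{eq:flux}
\Gamma_j(h)=\Gamma_j(H),\qquad\Gamma_j(1)=0,\qquad
\Gamma_{j+1}(g)-\Gamma_j(g)=\int_{M_j}(g\circ F-g)\,d\mu .
\end{equation}

We call a forward function \emph{harmonic on $[a,b)$} if $H\circ F=H$ on $\{a\le X<b\}$. Then
$\Gamma_j(H)$ has the same value $\Gamma$ for all $a\le j\le b$. The end $a$ is \emph{closed} if
$H$ is constant on $\{X<a\}$, and the end $b$ is closed if $H$ is constant on $\{X\ge b\}$. Let
$U\subset\Z$ be the set of cells beyond those ends which are not closed. Put $d(k)=\dist(k,U)$,
with $d(k)=\infty$ if both ends are closed.

\begin{proposition}\label{prop:grad}
If $H$ is harmonic on $[a,b)$ with flux $\Gamma$, then for all $k$
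\[
P_k\le C\big(|\Gamma|+\|H\|_\infty e^{-\gamma d(k)}\big).
\]
\end{proposition}

\section{Proof of the Poincar\'e inequality}\label{ScP}

\subsection{Comparison of two standard pairs}
Fix a forward function $H$ and let $\Delta_n=E_{n+1}H-E_nH$. For a standard pair $\ell$ put
\[
\Omega(\ell)=\sum_{n\ge0}\theta^n\|\Delta_n\|_{L^2(\ell)},\qquad
[g]_\ell=\sup_{n\ge0}\theta^{-n}\|g-E_ng\|_{L^2(\ell)} .
\]
Since $H-\ell(H)=\sum\Delta_n$ in $L^2(\ell)$ and $\Delta_n$ is orthogonal to $E_ng$,
\begin{equation}\label{eq:mart}
\Big|\int g\,(H-\ell(H))\,d\ell\Big|\le[g]_\ell\,\Omega(\ell).
\end{equation}

Choose $n_1\ge n_0$ large, and then $\delta_0$ small, so that the growth lemma gives
\begin{equation}\label{eq:short}
\EXP_\ell|W_{n_1}|^{-1}\le\tfrac12|W|^{-1}\qquad\text{whenever }|W|<\delta_0.
\end{equation}
A pair is called \emph{long} if it is regular and $|W|\ge\delta_0$.

\begin{lemma}\label{lem:comp}
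\textup{(a)} Let $\ell,\ell'$ be standard pairs on curves $W,W'$ of length at least $t$. Let $E$
be the set of points of $W$ over $I$ which lie on an $I$-leaf meeting $W'$ over $I$. Then
\[
\ell(E)\,|\ell(H)-\ell'(H)|\le C_t\big(\Omega(\ell)+\Omega(\ell')\big).
\]
\textup{(b)} Let $\ell$ be long, $t$ small and $0\le u\le t$. Remove arcs of length $\sqrt t$
from both ends of $\ell$, normalize, and translate by $u$ in the $\varphi$-direction. The result
is a regular pair $\ell^u$, and
\[
|\ell(H)-\ell^u(H)|\le Ct^{1/8}\big(\Omega(\ell)+\Omega(\ell^u)\big).
\]
\end{lemma}

\begin{proof}
(a) Let $E'=\mathfrak hE$ and $g=\one_E$, and let $g'$ be the density of
$\mathfrak h_*(\ell|_E)$ with respect to $\ell'$. As $H$ is a forward function,
$\ell(gH)=\ell'(g'H)$. Also $\ell(g)=\ell'(g')=\ell(E)$. Thus \eqref{eq:mart} gives
\begin{equation}\label{eq:comp}
\ell(E)\,|\ell(H)-\ell'(H)|\le[g]_\ell\,\Omega(\ell)+[g']_{\ell'}\,\Omega(\ell').
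\end{equation}
The $I$-leaves are disjoint graphs over $I$, so they are ordered, and those which meet both
curves over $I$ form an interval in this order. Hence Lemma \ref{lem:leaf} applies to both $E$
and $E'$. By Lemma \ref{lem:std}(a,d), $g'$ is bounded by $C_t$, and its oscillation on the
intersection of $E'$ with an element of $\cP_n$ is at most $C_t\theta_0^n$. So both brackets in
\eqref{eq:comp} are at most $C_t$.

(b) The shortened curve is at distance at least $\sqrt t/C$ from $\cS$, so $\ell'=\ell^u$ is
regular. Divide its $r$-projection into $O(t^{-1/2})$ intervals $I$ with lengths in
$[\sqrt t,2\sqrt t]$. Let $E$ be the union of the corresponding sets from (a), and define
$E',g,g'$ as before, so that \eqref{eq:comp} holds. A point of either curve over $I$ belongs to
$E$, respectively $E'$, if it has $r^s\ge C\sqrt t$ and its $r$-coordinate is at distance at
least $Ct$ from the ends of $I$. By Lemma \ref{lem:std}(c), $E$ and $E'$ have probability
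$1-O(\sqrt t)$. By Lemma \ref{lem:std}(d), $g'=1+O(t^{1/3})$ on $E'$. So $g$ and $g'$ are
$O(t^{1/4})$-close to $1$ in $L^2$. Adding up the bounds of Lemma \ref{lem:leaf} over the
intervals, we obtain, for $g$ and likewise for $g'$,
\[
\|g-E_ng\|_{L^2}\le C\min\big(t^{1/4},\,t^{-1/2}\theta_0^n\big)\le Ct^{1/8}\theta^n .\qedhere
\]
\end{proof}

\subsection{Auxiliary norms}
Put
\begin{gather*}
N_k=|c_{k+1}-c_k|+\sup\{|\ell(H)-c_k|:\ \ell\text{ is a long pair in }M_k\},\\
\bN_k^2=\sum_je^{-2\eta|j-k|}(N_j^2+s_j^2),\qquad
\bD_k^2=\sum_je^{-2\eta|j-k|}(e_j+s_j^2).
\end{gather*}
These sequences are bounded because $H$ is, and $\bD_k\le P_k$.

\begin{lemma}\label{lem:aux}
If $\eta$ is small enough, then for every standard pair $\ell$ in $M_k$ and every $n\ge0$
\begin{gather}
|\ell(H)-c_k|+\Omega(\ell)\le C|W|^{-1/4}\bN_k,\label{eq:aux1}\\
\|\Delta_n\|_{L^2(M_k,\mu)}\le C\theta^{-n/2}\bD_k .\label{eq:aux2}
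\end{gather}
\end{lemma}

\begin{proof}
Let $\zeta'$ be the first $n\ge0$ such that $H$ is constant on the cell of $F^nx$. Let $\zeta$
be the minimum of $\zeta'$ and the first $n$ for which $\ell_n(x)$ is long. Iterating
\eqref{eq:short} gives $\Prob_\ell(\zeta\ge n)\le C2^{-n/n_1}/|W|$, and hence also
$\Prob_\ell(\zeta\ge n)\le C2^{-n/(4n_1)}|W|^{-1/4}$.

Up to time $n$ the orbit stays in cells with $|j-k|\le Kn+1$, where
$N_j+s_j\le Ce^{\eta Kn}\bN_k$. Before time $\zeta$, a step from $M_j$ changes $H$ by at most
$s_j$. At time $\zeta$, the mean of $H$ over $\ell_\zeta(x)$ is within $N_j$ of $c_j$, where $j$
is the current cell. Therefore, for small $\eta$,
\[
|\ell(H)-c_k|\le C\bN_k\,\EXP_\ell\big[(1+\zeta)e^{\eta K\zeta}\big]\le C|W|^{-1/4}\bN_k .
\]
In the same way,
\begin{equation}\label{eq:stop}
E_nH(x)=\ell_{n\wedge\zeta'}(x)(H)+O\Big(n\max_{|j-k|\le Kn+1}s_j\Big).
\end{equation}
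If $\zeta'\le n$, the first term is one of the $c_j$. Otherwise we apply the bound just proved
to $\ell_n(x)$, and use $\EXP_\ell|W_n|^{-1/2}\le C|W|^{-1/2}$. This gives
\[
\|E_nH-c_k\|_{L^2(\ell)}\le C(n+1)e^{\eta Kn}|W|^{-1/4}\bN_k,
\]
and the bound on $\Omega(\ell)$ follows.

For the pairs $\ell_x$, the first term in \eqref{eq:stop} is $h\circ F^{n\wedge\zeta'}$. Since
$\mu$ is invariant,
\[
\int_{M_k}(h\circ F^{n+1}-h\circ F^n)^2d\mu\le\sum_{|j-k|\le Kn+1}e_j .
\]
Thus $\|\Delta_n\|_{L^2(M_k)}\le C(n+1)e^{\eta Kn}\bD_k$, which implies \eqref{eq:aux2}.
\end{proof}

We fix such an $\eta$ and record three consequences. By \eqref{eq:aux1} with Lemma
\ref{lem:std}(c), and by \eqref{eq:aux2}, respectively,
\begin{equation}\label{eq:aux3}
\|h-c_k\|_{L^2(M_k)}\le C\bN_k,\qquad\int_{M_k}\Omega(\ell_x)\,d\mu(x)\le C\bD_k .
\end{equation}
If $d\nu=g\,d\mu$ is a test measure supported in $M_k$, then $H=h+\sum\Delta_n$, orthogonality
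and \eqref{eq:aux2} give
\begin{equation}\label{eq:aux4}
|\nu(H)-c_k\nu(1)|\le C\|\nu\|\big(\|h-c_k\|_{L^1(M_k)}+\bD_k\big).
\end{equation}

\subsection{A compactness argument}
The following lemma is proved in Appendix \ref{AppB}.

\begin{lemma}\label{lem:BV}
Consider a tube whose scatterers are only assumed to be $C^2$, with the same bounds on
curvature, distances and horizon. Let $f$ be bounded, with $f\circ F=f$ almost everywhere.
Suppose that $f$ has locally bounded variation in the interior of $M$, and that the integrals
$\int\cos\varphi\,d|\nabla f|$ over the components of $M$ are uniformly bounded. Then $f$ is
almost everywhere constant.
\end{lemma}

\begin{lemma}\label{lem:cpt}
For every $\eps>0$ there is $C_\eps$ such that
$\|h-c_k\|_{L^1(M_k\cup M_{k+1})}\le\eps\bN_k+C_\eps\bD_k$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{eq:aux3}, after translating and normalizing, there are tubes $Q_i$ and
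forward functions $H_i$ with
\begin{equation}\label{eq:contra}
c_0=0,\qquad\bN_0=1,\qquad\bD_0\to0,\qquad\|h_i\|_{L^1(M_0\cup M_1)}\ge\eps .
\end{equation}
For each fixed $j$ we then have $\bD_j\to0$, and $h_i$ is bounded in $L^2(M_j)$. Along a
subsequence the scatterers converge in $C^2$ to those of a tube $Q$ as in Lemma \ref{lem:BV}.
We identify the collision spaces by rescaling arclength. Then $F_i\to F$ almost everywhere. Put
$f_i=\arctan h_i$.

Let $\mathsf B=\mathsf B(z,t)$ be a small disc in a component of $M$. Let $G$ be the set of its
points with $r^s,r^u\ge C_2t$ in the tube $Q_i$, and let $I=[r(z)-C_1t,r(z)+C_1t]$. Choose $C_1$
large and then $C_2$ large. For any $x,y\in G$, the curve $W^s(x)$ is then an $I$-leaf which
meets $W^u(y)$ over $I$. Let $\tilde G$ be the union of the unstable manifolds meeting $G$.
Lemma \ref{lem:comp}(a) gives
\[
\ell_x(G)\,|h_i(x)-h_i(y)|\le C_t\big(\Omega(\ell_x)+\Omega(\ell_y)\big),\qquad x,y\in\tilde G.
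\]
If $\mu(G)>0$, choose $y$ so that $\Omega(\ell_y)$ is at most its average over $\tilde G$, and
integrate in $x$. By \eqref{eq:aux3},
\[
\int_G|h_i-h_i(y)|\,d\mu\le2C_t\int_{\tilde G}\Omega(\ell_x)\,d\mu\to0,
\]
uniformly in $z$. On $\mathsf B\setminus G$ we use $|f_i|\le\pi/2$. The points of our component
with $\min(r^s,r^u)<C_2t$ have measure $O(t)$, by Lemma \ref{lem:std}(c). So, for every compact
subset $O$ of the interior of the component and all small $t$,
\begin{equation}\label{eq:osc}
\limsup_{i\to\infty}\int_O\Big(\inf_{c\in\mathbb R}\int_{\mathsf B(z,t)}|f_i-c|\,d\mu\Big)dz\le Ct^3,
\end{equation}
where $C$ depends neither on $O$ nor on the component.

Let $f_i^t$ be the convolution of $f_i$ with a standard mollifier of radius $t/2$. For small $t$,
$\cos\varphi$ is constant up to a factor of two on each disc. Therefore \eqref{eq:osc}, applied
to a slightly larger compact set, implies
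\[
\limsup_i\int_O|f_i-f_i^t|\,d\mu\le Ct,\qquad\limsup_i\int_O|\nabla f_i^t|\,d\mu\le C .
\]
For fixed $t$ the functions $f_i^t$ are equicontinuous. By the first inequality, a subsequence
of $(f_i)$ converges in $L^1$, on every component, to a function $f$. By the second one and
lower semicontinuity, $\int\cos\varphi\,d|\nabla f|\le C$ on every component. Furthermore
$f\circ F=f$. Indeed, $f_i\circ F_i-f_i\to0$ because $e_j\to0$. Also $f_i\circ F_i\to f\circ F$
locally in $L^1$, as one sees by approximating $f$ by continuous functions and using that the
maps preserve measure.

By Lemma \ref{lem:BV}, $f$ is constant. Being bounded in $L^2$, the functions $h_i$ converge in
$L^1(M_0\cup M_1)$ to a finite constant. It is zero since $c_0=0$. This contradicts
\eqref{eq:contra}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:P}}
Let $\ell$ be a long pair in $M_k$ and put $\nu=t^{-1}\int_0^t\ell^u\,du$. By Lemma
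\ref{lem:comp}(b) and \eqref{eq:aux1}, $|\ell(H)-\nu(H)|\le Ct^{1/8}\bN_k$. The density of $\nu$
is $\frac13$-H\"older, with norm at most $C_t$, on a region bounded by four Lipschitz arcs, and
it vanishes elsewhere. So $\nu$ is a test measure with $\|\nu\|\le C_t$. We apply
\eqref{eq:aux4} and Lemma \ref{lem:cpt}, choosing first $t$ and then the $\eps$ of that lemma.
The lemma also bounds $|c_{k+1}-c_k|$. Altogether, for every $\eps>0$,
\[
N_k\le\eps\bN_k+C_\eps\bD_k .
\]
Square this inequality, multiply by $e^{-\eta|k-l|}$ and sum over $k$. Since
$\sum_ke^{-\eta|k-l|}e^{-2\eta|j-k|}\le Ce^{-\eta|j-l|}$, we get
\[
\sum_ke^{-\eta|k-l|}N_k^2\le C\eps^2\sum_ke^{-\eta|k-l|}N_k^2+C_\eps P_l^2 .
\]
Taking $\eps$ small, we conclude that $\bN_l\le CP_l$ for all $l$. The proposition now follows
from \eqref{eq:aux1}, \eqref{eq:aux3} and \eqref{eq:aux4}. A test measure is first split among
the boundedly many cells that it meets. \qed

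\section{Proof of the gradient estimate}\label{ScGrad}

Let $H$ be as in Proposition \ref{prop:grad} and put $\Psi_j=\Gamma_j((h-c_j)^2)$. By
Proposition \ref{prop:P}, $|\Psi_j|\le CP_j^2$. We claim that
\begin{equation}\label{eq:energy}
e_j=\Psi_{j+1}-\Psi_j+2\Gamma\,(c_{j+1}-c_j),\qquad s_j=0,\qquad\text{for }j\notin U.
\end{equation}
If $a\le j<b$, then $h\circ F=E_1H$ on $M_j$, so that $h\circ F-h$ is orthogonal to $h$ there.
If $j$ lies beyond a closed end, we may subtract a constant from $H$, which changes no term of
\eqref{eq:energy}, and assume that $H=0$ beyond that end. In both cases
\begin{equation}\label{eq:energy0}
e_j=\int_{M_j}(h^2\circ F-h^2)\,d\mu=\Gamma_{j+1}(h^2)-\Gamma_j(h^2).
\end{equation}
By \eqref{eq:flux}, $\Gamma_i(h^2)=\Psi_i+2c_i\Gamma_i(H)$. For each of $i=j,j+1$, either
$\Gamma_i(H)=\Gamma$ or $c_i=0$. This proves \eqref{eq:energy}.

For $j\in U$, each of $e_j,s_j^2,\Psi_j,\Psi_{j+1}$ is $O(\|H\|_\infty^2)$. Thus for all $j$
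\[
e_j+s_j^2\le\Psi_{j+1}-\Psi_j+C|\Gamma|P_j+C\|H\|_\infty^2\one_U(j).
\]
Let $w_j=e^{-2\gamma|j-k|}$ with $\gamma\le\eta/4$, and let $S=\sum w_jP_j^2<\infty$. With
constants independent of $\gamma$, we have $S\le C\sum w_j(e_j+s_j^2)$ and
$|w_j-w_{j-1}|\le C\gamma w_j$. Summation by parts and the Cauchy--Schwarz inequality give
\[
S\le C\gamma S+C|\Gamma|\sqrt{S/\gamma}+C\gamma^{-1}\|H\|_\infty^2e^{-2\gamma d(k)} .
\]
Fix $\gamma$ so that $C\gamma\le1/2$. Since $P_k^2\le S$, Proposition \ref{prop:grad} follows.
\qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:local}}\label{ScMain}

\subsection{Conductance}
Let $\tau_{a,b}=\min\{n\ge0:X(F^nx)\notin[a,b)\}$. Let $H_{a,b}$ be the indicator of the event
that $\tau_{a,b}<\infty$ and $X(F^{\tau_{a,b}}x)\ge b$. Since flights are straight, this is the
event of removal at the right end. The function $H_{a,b}$ is harmonic on $[a,b)$ and both ends
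are closed. Let $\varpi_a$ be the restriction of $\mu$ to $\{X\circ F^{-1}<a\le X\}$. It
describes the first collisions of the particles coming from the reservoir. The flux of
$H_{a,b}$ is therefore
\[
T_{a,b}:=\varpi_a(H_{a,b})=J^\cR_{a,b}.
\]
By Propositions \ref{prop:P} and \ref{prop:grad}, $1=c_b-c_{a-1}\le CLT_{a,b}$. Hence the
function $G_{a,b}=H_{a,b}/T_{a,b}$ satisfies
\begin{equation}\label{eq:G}
\Gamma=1,\qquad 0\le G_{a,b}\le CL,\qquad P_j\le C\ \text{ for all }j.
\end{equation}
For this function and $a\le j\le b$ we also have $1=\Gamma_j(h-c_j)\le CP_j$. As all $e_j$ are
bounded and all $s_j$ vanish, \eqref{eq:energy} gives, for $a\le k<l\le b$,
\begin{equation}\label{eq:lower}
l-k\le C\sum_{j=k}^{l-1}P_j^2\le C\sum_{j=k}^{l-1}e_j+C
\le C\big(\mu_l(G_{a,b})-\mu_k(G_{a,b})\big)+C .
\end{equation}
In particular $1/(CL)\le T_{a,b}\le C/L$.

\subsection{The harmonic coordinate}
Let $\nu$ be a test measure at $k\ge a$ with $\|\nu\|\le C$. General test measures only add a
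factor $\|\nu\|$ to the error terms.

The function $G_{a,b+1}-G_{a,b}$ is harmonic on $[a,b)$, has zero flux and vanishes on
$\{X<a\}$. So its $P_j$ are at most $CLe^{-\gamma(b-j)}$ for $j<b$. Summing the increments of
$c_j$ from $a-1$ to $k<b$, we get $|\nu(G_{a,b+1}-G_{a,b})|\le CLe^{-\gamma(b-k)}$. Hence
$V_a^-(\nu)=\lim_{b\to\infty}\nu(G_{a,b})$ exists, and
\begin{equation}\label{eq:Vm}
\nu(G_{a,b})=V_a^-(\nu)+O(e^{-\gamma L})\qquad\text{if }k-a\le\tfrac23L .
\end{equation}
By \eqref{eq:G}, $|V_a^-(\nu)|\le C(k-a+1)$.

Next we move the left end. Let $\delta_a=V^-_{a-1}-V_a^-$ and take $b=a+2(k-a)+3$. The function
$G_{a-1,b}-G_{a,b}$ is harmonic on $[a,b)$ with zero flux. So the two propositions and
\eqref{eq:Vm} give
\[
|\delta_a(\nu)-\nu(1)\delta_a(\mu_k)|+|\delta_a(\mu_{k+1})-\delta_a(\mu_k)|\le Ce^{-\gamma(k-a)}.
\]
We may therefore define $\beta_0^-=0$ and
$\beta_a^--\beta_{a-1}^-=\lim_{k\to\infty}\delta_a(\mu_k)$. Then $V_a^-(\nu)+\beta_a^-\nu(1)$
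changes by $O(e^{-\gamma(k-a)})$ when $a$ is replaced by $a-1$. Let $\xi(\nu)$ be its limit as
$a\to-\infty$. We obtain
\begin{equation}\label{eq:xi}
V_a^-(\nu)=\xi(\nu)-\beta_a^-\nu(1)-B_a^-(\nu),\qquad|B_a^-(\nu)|\le Ce^{-\gamma(k-a)},
\end{equation}
where the equality defines $B_a^-$.

The same argument, applied to $(1-H_{a,b})/T_{a,b}$ with the ends exchanged, produces
$\tilde\xi$, $\beta_b^+$ and $B_b^+$ such that $|B_b^+(\nu)|\le Ce^{-\gamma(b-k)}$ for $k<b$ and
\begin{equation}\label{eq:Vp}
\frac{\nu(1-H_{a,b})}{T_{a,b}}=\beta_b^+\nu(1)-\tilde\xi(\nu)+B_b^+(\nu)+O(e^{-\gamma L})
\qquad\text{if }b-k\le\tfrac23L .
\end{equation}
For $k$ in the middle third of $[a,b)$ we add \eqref{eq:Vm} and \eqref{eq:Vp}. This gives
\[
\nu(1)\big(T_{a,b}^{-1}-\beta_b^++\beta_a^-\big)=\xi(\nu)-\tilde\xi(\nu)+O(e^{-\gamma L}).
\]
Letting $b=-a\to\infty$, we see that $\xi(\nu)-\tilde\xi(\nu)$ is a fixed multiple of $\nu(1)$.
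We add this constant to $\tilde\xi$ and to all $\beta_b^+$, so that $\tilde\xi=\xi$. Taking
$\nu=\mu_k$, we find
\begin{equation}\label{eq:T}
T_{a,b}^{-1}=\beta_b^+-\beta_a^-+O(e^{-\gamma L}).
\end{equation}
Finally, for all $a\le k<b$,
\begin{equation}\label{eq:ruin}
\frac{\nu(1-H_{a,b})}{T_{a,b}}=\beta_b^+\nu(1)-\xi(\nu)+B_a^-(\nu)+B_b^+(\nu)+O(e^{-\gamma L}).
\end{equation}
In the right half of the tube this is \eqref{eq:Vp}. In the left half it follows from
\eqref{eq:Vm}, \eqref{eq:xi} and \eqref{eq:T}. In either case the boundary layer of the far end
is $O(e^{-\gamma L})$.

\subsection{The reservoir}
Since $m$ is invariant, $n^\cR_{a,b}$ is the restriction of $m$ to the points whose backward
orbit leaves the tube through $\{X=a\}$. For a point of the tube on the flight starting at $x$,
the indicator of this event is $1-H_{a,b}(\iota x)$. Thus
\[
n^\cR_{a,b}(A)=\nu_A(1-H_{a,b}).
\]
Put $\xi(A)=\xi(\nu_A)$ and $B_j^\pm(A)=B_j^\pm(\nu_A)$. Then \eqref{eq:T} and \eqref{eq:ruin}
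prove \eqref{eq:J}--\eqref{eq:B} for $\cR$.

\subsection{Proof of Theorem \ref{thm:local}}
By \eqref{eq:T} and \eqref{eq:ruin},
\begin{equation}\label{eq:loc}
\nu(G_{a,b})=\xi(\nu)-\beta_a^-\nu(1)+O\big(\|\nu\|e^{-\gamma\min(k-a,\,b-k)}\big).
\end{equation}
Let $b=-a\to\infty$ in \eqref{eq:G} and \eqref{eq:lower}. We get $\xi_k=\xi(\mu_k)+O(1)$ and the
bounds on $\xi_l-\xi_k$. From \eqref{eq:xi} with $a=k$ we get $\beta_k^-=\xi_k+O(1)$.

Suppose that two tubes coincide over $[k-n,k+n]$, with $n$ large, and put $p=\lfloor n/4\rfloor$.
For $|j-k|\le p$, formula \eqref{eq:loc} expresses $\xi_j-\xi_k$ in terms of $G_{k-2p,k+2p}$, up
to $O(e^{-\gamma n})$. It expresses $\xi_{k+p}-\beta_k^-$ in terms of $G_{k,k+2p}$ with the same
accuracy. These expressions are the same for both tubes. The statements about $\beta_k^+$ are
symmetric. \qed

\subsection{Exit times}
To treat singular sources we need a rough bound on the lifetime of a particle.

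\begin{lemma}\label{lem:exit}
For every standard family, $\Prob_\cG(\tau_{a,b}>n)\le CZ(\cG)e^{-\gamma n/L^2}$.
\end{lemma}

\begin{proof}
It suffices to consider one pair $\ell$ in $\{a\le X<b\}$. Write $\tau=\tau_{a,b}$ and let
$H=1-(1-1/N)^\tau$, where $N\ge2$. This forward function vanishes outside $[a,b)$, and
$|H\circ F-H|\le1/N$ inside. So $s_j\le1/N$ inside and $s_j=0$ outside. Identity
\eqref{eq:energy0} holds exactly outside. Inside it holds up to $O(1/N)$, because
$E_0(h\circ F-h)=E_0(H\circ F-H)$. Summing over $j\in\Z$, we get $\sum P_j^2\le CL/N$. By
Proposition \ref{prop:P} and the Cauchy--Schwarz inequality, $|c_k|+P_k\le CL/\sqrt N$ for all
$k$. Therefore
\[
\Prob_\ell(\tau>N)\le C\ell(H)\le CLN^{-1/2}/|W| .
\]
Put $p_i=\Prob_\ell(\tau>iN)$ and $z_i=\EXP_\ell(|W_{iN}|^{-1}\one_{\{\tau>iN\}})$. Given
$\eps>0$, let $N$ be a large enough multiple of $L^2$. The last bound and the growth lemma,
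applied to the surviving pairs at time $iN$, give $p_{i+1}\le\eps z_i$ and
$z_{i+1}\le Cp_i+\eps z_i$. For small $\eps$ this implies $p_i\le C2^{-i}/|W|$.
\end{proof}

\subsection{General sources}
Let the source be a standard family $\cG$, and put $\alpha=V_a^-(\cG)\in[0,CZ]$. Since
$J^\cG_{a,b}=\cG(H_{a,b})$, formula \eqref{eq:Vm} gives
\begin{equation}\label{eq:JG}
J^\cG_{a,b}=\alpha T_{a,b}+O(Ze^{-\gamma L}),
\end{equation}
and \eqref{eq:J} follows from \eqref{eq:T}.

Fix $k\ge a$ and $A\in\cA_k$ with $\|A\|\le1$. For $b>k$ put
$\epsilon_b=n^\cG_{a,b}(A)-\alpha\,n^\cR_{a,b}(A)$. Put $\epsilon_k=0$, in accordance with the
fact that a tube ending at $k$ has no particles in cell $k$. We claim that
\begin{equation}\label{eq:tele}
|\epsilon_{b+1}-\epsilon_b|\le CZe^{-\gamma(b-a)}\qquad\text{for }b\ge k .
\end{equation}
Granting this, define $B_\cG(A)=\lim_b\epsilon_b$. It satisfies \eqref{eq:B}, and
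$\epsilon_b=B_\cG(A)+O(Ze^{-\gamma L})$. The bracket in \eqref{eq:n} is $O(L)$. So
\eqref{eq:n} follows from the case of the reservoir and \eqref{eq:JG}. Letting $b\to\infty$ and
using monotone convergence for $A\ge0$, we get the formula for $n^\cG_{a,\infty}$.

It remains to prove \eqref{eq:tele}. By Lemma \ref{lem:exit} we may assume that $L=b-a$ is
large. Define
\[
Y(x)=\int_{t_{a,b}}^{t_{a,b+1}}A(\Phi^tx)\,dt\quad\text{if }a\le X(x)<b,\qquad
Y(x)=0\quad\text{otherwise}.
\]
Then $\epsilon_{b+1}-\epsilon_b=\cG(Y)-\alpha\,\varpi_a(Y)$. We approximate $Y$ by a harmonic
function. Let $l=a+\lfloor L/2\rfloor$, and let $\pi y$ be the midpoint of $W^s(y)$. Define
$H(x)$ to be $Y(\pi F^{\tau_{a,l}}x)$, truncated at the levels $\pm L^4$. Put $H=0$ where
$\tau_{a,l}=\infty$. This is a forward function. It is harmonic on $[a,l)$ and vanishes on
$\{X<a\}$, so its flux is $\varpi_a(H)$.

Let $a\le X(x)<l$ and $y=F^{\tau_{a,l}}x$. Then $Y(x)=Y(y)$. The orbits of $y$ and $\pi y$ visit
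the same cells. Hence $Y(y)$ and $Y(\pi y)$ are the sums of $\bar A$ along these two orbits over
the same set of times. All these times are at least $L/(4K)$, since the particle must first
reach $\{X=b\}$. By then the two orbits are $\delta$-close, where $\delta=C\Lambda^{-L/(4K)}$.
Writing $\tau=\tau_{a,b+1}$, we get from \eqref{eq:flight} that
\[
|H(x)-Y(x)|\le C\sum_{n\ge0}\one_{\{\tau>n\}}\chi_\delta(F^nx)+K\tau\one_{\{K\tau>L^4\}} .
\]
The Cauchy--Schwarz inequality, \eqref{eq:chi} and Lemma \ref{lem:exit} give
$\cG(|H-Y|)\le CZe^{-\gamma L}$. Likewise $\varpi_a(|H-Y|)\le Ce^{-\gamma L}$, because $\varpi_a$
is dominated by a bounded combination of the standard families $\mu_j$, $a\le j\le a+K$.

Now $H-\varpi_a(H)G_{a,l}$ is harmonic on $[a,l)$. It has zero flux, vanishes on $\{X<a\}$ and
is bounded by $CL^5$. By the two propositions, its $\cG$-integral is $O(Ze^{-\gamma L})$.
Together with \eqref{eq:Vm}, this yields $\cG(H)=\alpha\,\varpi_a(H)+O(Ze^{-\gamma L})$. Thus
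\eqref{eq:tele} holds, and Theorem \ref{thm:main} is proved. \qed

\section{Proof of the corollaries}\label{ScCor}

\subsection{Proof of Corollary \ref{cor:per}}
By \eqref{eq:T} and \eqref{eq:loc}, the objects $\xi$ and $\beta^\pm$ are determined by the tube
up to a common additive constant. So translation by one cell adds the same number $R$ to all of
them, and $1/C\le R\le C$ by Theorem \ref{thm:local}. Put $\lambda=(\beta_0^+-\beta_0^-)/R$ and
$\lambda'=(\beta_0^+-\xi_0)/R$. The first three formulas follow from Theorem \ref{thm:main} once
we know that $R^{-1}=D\,m(\one_0)$.

Apply the notation of Section \ref{ScRes} to $H_N=G_{-N,N}+\beta^-_{-N}$. By \eqref{eq:loc},
$h_N(x)\to u(x):=\xi(\ell_x)$ almost everywhere. By \eqref{eq:G} and Proposition \ref{prop:P},
the convergence is dominated on $M_j$ by $C_j|W^u|^{-1/4}$, so it holds in $L^2(M_j)$. Since
$E_nH_N=h_N\circ F^n$ on $M_j$ for large $N$, the sequence $u\circ F^n$ is a martingale with
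respect to $(\cP_n)$. The function $u-RX$ is periodic. In the limit of \eqref{eq:energy} we
therefore have $\Psi_1=\Psi_0$, and so $\int_{M_0}(u\circ F-u)^2d\mu=2R$. The martingale
increments are stationary, whence
\[
\int_{M_0}(u\circ F^n-u)^2d\mu=2Rn .
\]
As $u\circ F^n-u-R(X\circ F^n-X)$ is bounded in $L^2(M_0)$, we get $R^2\sigma^2\mu(M_0)=2R$.
This is the required identity.

For $A\in\cA_k$, orthogonality and \eqref{eq:aux2} give
$|\nu_A(H_N-E_nH_N)|\le C\|A\|\theta^{n/2}$, uniformly in $N$. Hence
$\xi(A)=\lim_n\nu_A(u\circ F^n)$. The Sinai billiard map on the torus is mixing
\cite[Chapter 6]{CM}, so $\nu_A((u-RX)\circ F^n)\to m(A)\,\mu_0(u-RX)$. Time reversal now gives
\eqref{eq:LM}. \qed

\subsection{Proof of Corollary \ref{cor:rand}}
By Theorem \ref{thm:local}, $R(\omega)=\xi_1-\xi_0$ is a H\"older function on the full shift.
Its Birkhoff sums are $\xi_k-\xi_0$, and its mean $\bar R$ is positive. For such a function
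\[
L^{-1/2}\big(\bar RxL-(\xi_{\lfloor xL\rfloor}-\xi_0)\big)\Rightarrow v\,w(x)
\]
for some $v\ge0$ \cite[\S21]{Bi}. Moreover, $v=0$ only if $R-\bar R$ is a continuous coboundary,
in which case $R$ has average $\bar R$ on every periodic orbit \cite[Chapter 4]{PP}. By Theorems
\ref{thm:main} and \ref{thm:local}, uniformly in $\omega$ and $0\le k<L$,
\[
\frac1{J^\cR_{0,L}}=\xi_L-\xi_0+O(1),\qquad
\frac{n^\cR_{0,L}(\one_k)}{m(\one_k)}=1-\frac{\xi_k-\xi_0}{\xi_L-\xi_0}+O(1/L).
\]
Expanding these expressions to first order completes the proof. \qed

\appendix

\section{Proof of Lemma \ref{lem:leaf}}\label{AppA}

We show that $E$ is close to a union of not too many intervals. Let $p$ be a large integer. Call
$x\in W$ \emph{good} if $r_j(x)\ge\Lambda^{-\max(j,p)/2}$ for all $j\ge0$. By the growth lemma,
the other points have probability at most $Cp\Lambda^{-p/2}/|W|$.

Let $x$ be good. By Lemma \ref{lem:std}(c), $r^s(x)>0$ and $r^s(F^px)\ge\Lambda^{-p/2}/C$. On the
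other hand, $|F^pW^s(x)|\le C\Lambda^{-p}$. So the closure of $F^pW^s(x)$ lies inside
$W^s(F^px)$. Let $z$ be an endpoint of $W^s(x)$. If none of $z,Fz,\dots,F^pz$ were in $\cS$, we
could extend $W^s(x)$ beyond $z$ by pulling back $W^s(F^px)$. So there is a first $j\le p$ with
$F^jz\in\cS$. Either $F^jz\in\partial M$, or $F^j$ is continuous at $z$ and $F^jz$ is on the
boundary of the rectangle containing $F^jx$. That rectangle has height at least
$\Lambda^{-p/2}/C$. Hence $z\in\Sigma_p$, where $\Sigma_p$ is the union of the preimages under
$F^0,\dots,F^p$ of $\partial M$, of the vertical lines, and of the homogeneity lines with index
at most $C\Lambda^{p/6}$.

Since the horizon is finite, the singularities of $F^{-1}$ on a scatterer form boundedly many
increasing curves. So the preimage of a horizontal or vertical segment, or of a decreasing
curve, consists of boundedly many decreasing curves and points. By induction, the part of
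$\Sigma_p$ over $I$ is a union of at most $C^p$ connected sets $S$. None of them meets an
$I$-leaf.

For each $S$, let $V_S$ be the convex hull in $V$ of the good points whose stable manifold has an
endpoint on $S$. We claim that $V_S\cap E=\emptyset$. Suppose that $y\in V_S\cap E$. The leaf
$W^s(y)$ has no endpoint over $I$. So there are good points $x_1,x_2\in V$, below and above this
leaf, whose stable manifolds end on $S$. Stable manifolds do not cross. Therefore $S$ has points
both below and above the leaf, which is impossible since $S$ is connected and lies over $I$.

Conversely, if $x\in V\setminus E$ is good, then $W^s(x)$ has an endpoint over $I$, so $x$
belongs to some $V_S$. Thus $E$ differs from $V\setminus\bigcup_SV_S$ only by points which are
not good. The indicator of the latter set is constant on all but $2C^p+2$ elements of $\cP_n$,
and each element has probability at most $C\Lambda^{-n}/|W|$. Consequently,
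\[
\|\one_E-E_n\one_E\|_{L^2(\ell)}^2\le C\big(p\Lambda^{-p/2}+C^p\Lambda^{-n}\big)/|W| .
\]
For large $n$ we take $p$ to be a small fixed fraction of $n$. For bounded $n$ the lemma is
trivial. \qed

\section{Proof of Lemma \ref{lem:BV}}\label{AppB}

We use three elementary properties of dispersing billiards, which need only $C^2$ boundaries
\cite[Chapter 4]{CM}. First, $F^n$ is a local $C^1$ diffeomorphism along orbits without
tangencies. Second, the interior points with a tangency in the future lie on countably many
$C^1$ curves of strictly negative slope. Third, a nonzero vector with $dr\,d\varphi\ge0$ is
mapped into the unstable cone, after which $\cos\varphi\,|dr|$ grows by a fixed factor
$\Lambda_1>1$ at each step.

Let $\Sigma^s$ be the essential boundary of $\{f>s\}$, that is, the set of interior points at
which this set has neither density $0$ nor density $1$. Let $\mathcal H^1$ denote length. By the
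coarea formula and the theorems of De Giorgi and Federer \cite[Chapter 3]{AFP}, $\Sigma^s$ is
countably rectifiable for almost every $s$, and
\begin{equation}\label{eq:coarea}
\int_{\mathbb R}ds\int_{\Sigma^s}\frac{\cos\varphi}{1+X^2}\,d\mathcal H^1
=\int\frac{\cos\varphi}{1+X^2}\,d|\nabla f|<\infty .
\end{equation}
So, for almost every $s$,
\begin{equation}\label{eq:poly}
\int_{\Sigma^s\cap\{|X|\le n\}}\cos\varphi\,d\mathcal H^1\le C_sn^2,\qquad n\ge1 .
\end{equation}

Suppose that $\mathcal H^1(\Sigma^s)>0$ for such an $s$. Then $\Sigma^s$ contains a subset $E$ of
positive length of some $C^1$ curve. After shrinking $E$, and reversing time if necessary, we may
assume that the tangent to the curve satisfies $dr\,d\varphi\ge0$ on $E$. Two $C^1$ curves have
only countably many transversal intersections. So, after removing a countable set, no point of
$E$ has a tangency in its future. The set $\{f>s\}$ is invariant, and local diffeomorphisms
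preserve essential boundaries. Hence
\[
F^nE\subset\Sigma^s\cap\{|X|\le Kn+C_E\}.
\]
As $F^n$ is injective, the area formula gives
$\int_{F^nE}\cos\varphi\,d\mathcal H^1\ge\Lambda_1^n/C_E$. This contradicts \eqref{eq:poly}.

By \eqref{eq:coarea}, $\nabla f=0$. So $f$ is constant on each component of $M$. By invariance,
the constants agree for any two scatterers joined by a non-grazing flight. Suppose that the
constants are not all equal. Among the pairs of lifted scatterers with different constants,
choose one whose distance is within $1/(2K)$ of the infimum. The shortest segment between them
meets no third scatterer, since otherwise there would be such a pair closer by at least $1/K$.
This segment is therefore a non-grazing flight, a contradiction. \qed

\begin{thebibliography}{BNPP}

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and
free discontinuity problems}, Oxford University Press, 2000.

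\bibitem[BGG]{BGG} F. Barra, P. Gaspard, T. Gilbert, Fractality of the non-equilibrium
stationary states of open volume-preserving systems: I. Tagged particle diffusion,
\emph{Phys. Rev. E} \textbf{80} (2009); arXiv:0903.3476.

\bibitem[BNPP]{BNPP} G. Basile, A. Nota, F. Pezzotti, M. Pulvirenti, Derivation of the Fick's
law for the Lorentz model in a low density regime, \emph{Comm. Math. Phys.} \textbf{336}
(2015); arXiv:1404.4186.

\bibitem[Bi]{Bi} P. Billingsley, \emph{Convergence of probability measures}, Wiley, 1968.

\bibitem[CL]{CL} G. Canestrari, M. Lenci, K-mixing for aperiodic Lorentz gases,
arXiv:2607.24498.

\bibitem[CM]{CM} N. Chernov, R. Markarian, \emph{Chaotic billiards}, Math. Surveys and
Monographs \textbf{127}, AMS, 2006.

\bibitem[CS]{CS} N. Chernov, N. Sim\'anyi, Flow-invariant hypersurfaces in semi-dispersing
billiards, \emph{Ann. Henri Poincar\'e} \textbf{8} (2007); arXiv:math/0603360.

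\bibitem[CPSV]{CPSV} F. Comets, S. Popov, G. M. Sch\"utz, M. Vachkovskaia, Knudsen gas in a
finite random tube: transport diffusion and first passage properties, \emph{J. Stat. Phys.}
\textbf{140} (2010); arXiv:1004.1206.

\bibitem[CLS]{CLS} G. Cristadoro, M. Lenci, M. Seri, Recurrence for quenched random Lorentz
tubes, \emph{Chaos} \textbf{20} (2010), 023115.

\bibitem[DL]{DL} M. F. Demers, C. Liverani, Recent progress in the application of transfer
operators to dispersing billiards, arXiv:2606.10155.

\bibitem[DG]{DG} D. Dolgopyat, I. Goldsheid, Constructive approach to limit theorems for
recurrent diffusive random walks on a strip, arXiv:2008.11072.

\bibitem[DN]{DN} D. Dolgopyat, P. N\'andori, Non equilibrium density profiles in Lorentz tubes
with thermostated boundaries, \emph{Comm. Pure Appl. Math.} \textbf{69} (2016);
arXiv:1405.2304.

\bibitem[DSV]{DSV} D. Dolgopyat, D. Sz\'asz, T. Varj\'u, Limit theorems for locally perturbed
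planar Lorentz processes, \emph{Duke Math. J.} \textbf{148} (2009), 459--499.

\bibitem[Ga]{Ga} P. Gaspard, \emph{Chaos, scattering and statistical mechanics}, Cambridge
University Press, 1998.

\bibitem[Le]{Le} M. Lenci, Aperiodic Lorentz gas: recurrence and ergodicity, \emph{Ergodic
Theory Dynam. Systems} \textbf{23} (2003), 869--883.

\bibitem[NT]{NT} P. N\'andori, T. Teolis, Local equilibrium in planar non interacting particle
systems, arXiv:2008.01986.

\bibitem[PP]{PP} W. Parry, M. Pollicott, \emph{Zeta functions and the periodic orbit structure
of hyperbolic dynamics}, Ast\'erisque \textbf{187--188}, 1990.

\bibitem[SYZ]{SYZ} M. Stenlund, L.-S. Young, H. Zhang, Dispersing billiards with moving
scatterers, \emph{Comm. Math. Phys.} \textbf{322} (2013); arXiv:1210.0011.

\bibitem[To]{To} R. A. Toupin, Saint-Venant's principle, \emph{Arch. Rational Mech. Anal.}
\textbf{18} (1965), 83--96.

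\end{thebibliography}

\end{document}
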